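# Polynomial invariants of recursive affine programs and the complexity of Zariski closures of matrix monoids

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the Zariski closure of the image of a context-free language in a monoid of rational matrices is computable. Hence one can compute all polynomial invariants of an affine program with recursive procedure calls, which was an open problem. The algorithm runs in triply exponential time. For finitely generated matrix monoids, where no elementary bound was known, we obtain doubly exponential time. For matrix groups we compute defining equations in singly exponential time. In each case the number of exponentials is optimal. The main tool is Brion's description of an algebraic semigroup near an idempotent.

## 1. Introduction

Let $\varphi:\Sigma^*\to M_d(\mathbb Q)$ be a monoid morphism and let $\mathcal L\subseteq\Sigma^*$. We want to compute the Zariski closure of $\varphi(\mathcal L)$ in $M_d(\mathbb C)$. When $\mathcal L$ is the set of execution paths of a program with affine assignments and nondeterministic branching, this yields all polynomial invariants of the program. Programs without recursion give regular languages. Recursive programs give context-free languages.

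### Previous results

To my knowledge, the best previous results are as follows.

* **Groups.** Derksen, Jeandel and Koiran [DJK] showed that the closure of a finitely generated group is computable. Nosan, Pouly, Schmitz, Shirmohammadi and Worrell [NPSSW] gave an elementary time bound, which is tenfold exponential in the corrected version of their paper.
* **Monoids.** Hrushovski, Ouaknine, Pouly and Worrell [HOPW] proved computability for finitely generated monoids, and hence for regular languages. As recorded in 2026 in [AGLSW, §8], no elementary upper bound was known.
* **Context-free languages.** Müller-Olm and Seidl [MS] compute the invariants of recursive affine programs up to a prescribed degree. For the problem without a degree bound, see [MPS, §8]. Ait El Manssour, Naraghi, Shirmohammadi and Worrell [ANSW] proved computability for one-counter languages and uncomputability for indexed languages. They state the context-free case as open.

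### New results

Write $\exp_k$ for the $k$-fold iterate of $x\mapsto2^x$. The *degree* of a closed set is the sum of the degrees of its irreducible components.

**Theorem A.** Let $X=\overline{\varphi(\mathcal L)}$, and let $n$ be the bit length of the input.

1. If $\mathcal L$ is given by a context-free grammar, then $\deg X\le\exp_3(n^{O(1)})$. Generators of the ideal of $X$ can be computed in time $\exp_3(n^{O(1)})$.
2. If $\mathcal L=\Sigma^*$, both bounds improve to $n^{2^{\operatorname{poly}(d)}}$.
3. If moreover the matrices are invertible, then $\deg X\le n^{\operatorname{poly}(d)}$. Polynomials with zero set $X$ can be computed in time $n^{\operatorname{poly}(d)}$.
4. In these three cases there are inputs for which every system of equations for $X$ contains a polynomial of degree at least $\exp_3(n^{\Omega(1)})$, $\exp_2(n^{\Omega(1)})$ and $\exp_1(n^{\Omega(1)})$, respectively. In the first two cases the same lower bound holds for the number of monomials.

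Part 1 follows from a more general statement. A *multilinear system* is a finite set of multilinear operations $(\mathbb Q^d)^k\to\mathbb Q^d$ of various arities $k\ge0$, including at least one constant. Its *reachable set* $R$ is the least set closed under these operations.

**Theorem B.** For a multilinear system of dimension $d$ and bit length $n$,
$$\deg\overline R\le 2^{\,n^{2^{\operatorname{poly}(d)}}}.$$
Generators of the ideal of $\overline R$ can be computed within a time bound of the same form.

Section 7 also gives applications to multiple context-free grammars and weighted tree automata.

### Method

For an idempotent $e$ of an algebraic semigroup $S$, Brion [B, §2.2] considers the open set $U(e)$ of those $x$ for which $exe$ is a unit of $eSe$. He shows that the elements of $U(e)\,e\,U(e)$ satisfy
$$z=ze\,(eze)^{-1}\,ez$$
[B, Lemma 2.11]. We use this formula to replace a long stretch of a derivation tree, together with all the subtrees attached to it, by one unit of $eSe$. At most $4^d$ idempotents are needed, and their unit groups can grow only boundedly often. This bounds the nesting of recursive calls that the closure can detect (Section 5).

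Several other ideas are borrowed:

* the filtration of trees underlying Newton's method in program analysis [EKL];
* descent on rank and the use of exterior powers [HOPW];
* chain conditions for groups, and the use of Schreier generators with Masser's bound [NPSSW];
* stable factors in long matrix products, which go back to Jacob, Reutenauer and Okniński (see also [ANSW]);
* the classical congruence subgroup arguments of Minkowski, Borel and Serre (compare [SV, Lemma 63]).

## 2. Preliminaries

Closures are Zariski closures over $\mathbb C$. The symbol $\operatorname{poly}(d)$ denotes a quantity at most $(2d)^c$ for an absolute constant $c$. The symbol $\kappa$ denotes a quantity at most $2^{\operatorname{poly}(d)}$. Both may change from one occurrence to the next. In particular, $\kappa^{\operatorname{poly}(d)}$ is again of the form $\kappa$.

### Degrees

We use the following standard facts [H].

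* Degree is subadditive for unions and submultiplicative for products and intersections. It does not increase on taking the closure of a linear image.
* Consequently, if $F$ is a polynomial map to $\mathbb C^q$ of degree at most $m$, where $m\ge1$, then $\deg\overline{F(X)}\le m^q\deg X$.
* A closed set $X$ is the zero set of polynomials of degree at most $\deg X$.

**Lemma 2.1.** If $X\subseteq\mathbb C^q$ has degree at most $\delta\ge1$, its ideal is generated in degree at most $(2\delta)^{2^{O(q)}}$.

*Proof.* Assume $X$ is nonempty and proper. Let $J$ be generated by the polynomials of degree at most $\delta$ that vanish on $X$.

Let $X_i$ be a component, of dimension $t$. Choose $h_i$ of degree at most $\delta-\deg X_i$ that vanishes on the other components but not on $X_i$. Choose linear coordinates in which $X_i$ projects finitely onto the first $t$ coordinates. For $j>t$, let $f_{ij}(x_1,\dots,x_t,x_j)$ be the irreducible equation of the corresponding projection of $X_i$. Then $h_if_{ij}\in J$, and $\partial_jf_{ij}$ is not identically zero on $X_i$.

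Put $h=\sum_i h_i\prod_j\partial_jf_{ij}$. It has degree at most $(q+1)\delta$ and vanishes on no component. At a point of $X_i$ where $h\ne0$, the $q-t$ differentials of the $h_if_{ij}$ are independent, so the scheme defined by $J$ is smooth there. The ideal of $X$ is therefore
$$J:h^\infty=(J+(1-yh))\cap\mathbb C[x].$$
By Dubé [D], an ideal in $q+1$ variables generated in degree at most $\Delta$ has, for any monomial order, a Gröbner basis of degree at most $(2\Delta)^{2^{O(q)}}$. Apply this with an order that eliminates $y$. ∎

Put $\nu(D)=(D+1)^{d^2}$. The next lemma is the usual linearisation argument, as in [MS].

**Lemma 2.2.** Let $A\subseteq M_d(\mathbb C)$. If a polynomial of degree at most $D$ is not identically zero on the monoid generated by $A$, then it is nonzero at a product of fewer than $\nu(D)$ elements of $A$.

*Proof.* Let $I_j$ be the space of polynomials of degree at most $D$ that vanish on all products of length at most $j$. Then
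$$I_{j+1}=\{p\in I_j: p(a\,\cdot)\in I_j\text{ for all }a\in A\}.$$
So this descending chain is constant from its first repetition onwards, and $\dim I_0<\nu(D)$. ∎

### Trees and contexts

A multilinear system is encoded by listing all coefficients in binary, with $d$ and the arities in unary. Thus $n\ge2$ bounds $d$, the arities and the number of operations.

A *tree* is a term built from the operations, and $R$ is the set of values of trees. A *context* is a tree in which one leaf is a hole. By multilinearity its value is a $d\times d$ matrix, and substituting one context into another multiplies the matrices. A context is *elementary* if the hole is a child of the root. The other children are then its *side trees*.

The *size* of a tree or context is its number of operation nodes. Clearing denominators shows that the entries of the value of an object of size $s$ have $O(n(s+1))$ bits.

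## 3. Groups

For an idempotent $e\in M_d(\mathbb C)$, put
$$G_e=\{x:x=exe,\ \operatorname{rk}x=\operatorname{rk}e\}\cong \mathrm{GL}(\operatorname{im}e).$$
Inverses of elements of $G_e$ are taken in this group. Recall that a nonempty closed subsemigroup of an algebraic group is a subgroup.

A matrix $g$ is *stable* if $\operatorname{rk}g^2=\operatorname{rk}g$. In that case $g\in G_{e(g)}$, where $e(g)$ is the projection onto $\operatorname{im}g$ along $\ker g$. The set
$$C(g)=\overline{\{g^j:j\ge1\}}$$
contains $e(g)$ and $g^{-1}$. If $g$ is rational, so is $e(g)$. Call $g$ *neat* if it is stable and its nonzero eigenvalues generate a torsion-free group.

We use a weak form of Masser's theorem [M]. Let $\alpha_1,\dots,\alpha_r$ be nonzero elements of a number field of degree $\Delta$, with logarithmic heights at most $h$, where $h\ge1$. Then their lattice of multiplicative relations is generated by vectors of norm at most $(2r\Delta h)^{O(r)}$.

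**Lemma 3.1.** If $g$ is a neat rational matrix of bit length at most $B\ge2$, then $C(g)$ is irreducible and has degree at most $B^{\operatorname{poly}(d)}$.

*Proof.* Restrict $g$ to its image, of dimension $r$. Write its Jordan decomposition as $g=tu$, in a complex basis in which $t$ is diagonal. The closed group generated by $g$ is $TU$, where $T$ is the closed group generated by $t$ and $U=\{\exp(z\log u):z\in\mathbb C\}$.

The character group of $T$ is the group generated by the eigenvalues. It is torsion-free, so $T$ is connected and $C(g)$ is irreducible.

The eigenvalues have height $B^{O(1)}$ and lie in a field of degree at most $d!$. By Masser's theorem, $\overline T\subseteq\mathbb C^r$ is a component of the zero set of at most $r$ binomials of degree $B^{\operatorname{poly}(d)}$. Finally, $C(g)$ is the closure of the image of $\overline T\times\mathbb C$ under a map of degree at most $d$. ∎

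**Proposition 3.2.** Let $g_1,\dots,g_t\in G_e$, $t\ge1$, be rational matrices of total bit length at most $B\ge2$. Let $G$ be the closed subgroup of $G_e$ that they generate.

(a) $[G:G^\circ]\le6^{d^2}$.

(b) The closure $\overline G\subseteq M_d(\mathbb C)$ is a union of at most $6^{d^2}$ sets $\overline{u\,C(w_1)\cdots C(w_k)}$ with $k\le d^2$. Here $u$ and the $w_j$ are nonempty products of the $g_i$, without inverses, of length at most $B^{\operatorname{poly}(d)}$, and the $w_j$ are neat.

(c) $\deg\overline G\le B^{\operatorname{poly}(d)}$.

*Proof.* Assume $r=\operatorname{rk}e\ge1$. Using a basis of $\operatorname{im}e$ chosen among the columns of $g_1$, view the $g_i$ as elements of $\mathrm{GL}_r(\mathbb Q)$ of total bit length $B^{O(1)}$. Let $\Gamma$ be the abstract group that they generate.

Call an odd prime $p$ *admissible* if $\Gamma\subseteq\mathrm{GL}_r(\mathbb Z_{(p)})$. At most $B^{O(1)}$ primes are inadmissible, so there is an admissible $p\le B^{O(1)}$.

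For any admissible $p$, let $\pi:\Gamma\to Q\subseteq\mathrm{GL}_r(\mathbb F_p)$ be reduction onto its image, with kernel $\Gamma_p$. The eigenvalues of elements of $\Gamma_p$ lie in the group
$$\{\lambda\in\overline{\mathbb Q}_p:|\lambda-1|_p\le1/p\},$$
which is torsion-free because $p$ is odd. So all elements of $\Gamma_p$ are neat.

Represent each $q\in Q$ by a positive word $v_q$ of length less than $|Q|$, with $v_1$ empty. By Schreier's lemma, $\Gamma_p$ is generated by the elements
$$v_qg_iv_{q'}^{-1}=(v_qg_iv_{q'^{-1}})(v_{q'}v_{q'^{-1}})^{-1},\qquad q'=q\pi(g_i).$$
Hence $\Gamma_p$ is generated by a set $W$ of nonempty positive words of length less than $2p^{d^2}$.

Start with $Z=\{e\}$. While some $w\in W$ makes $\overline{Z\,C(w)}$ larger than $Z$, replace $Z$ by that set. The sets obtained are irreducible, so the process stops after at most $d^2$ steps. The final $Z$ is stable under right multiplication by $W^{\pm1}$, so $Z=\overline{\Gamma_p}$. Thus the closure of $\Gamma_p$ in $G$ is connected and of finite index, and it equals $G^\circ$.

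Let $m=[G:G^\circ]$. We have shown that $m$ divides $|\mathrm{GL}_r(\mathbb F_p)|$ for every admissible $p$. Hence $m$ divides $\prod_{i=1}^r(p^i-1)$ for all large primes $p$. Write $m=2^am'$ with $m'$ odd. By Dirichlet's theorem we may take $p\equiv3\pmod{2^a}$ and $p\equiv2\pmod{m'}$. Then
$$m\le\prod_{i=1}^r(3^i-1)(2^i-1)\le6^{d^2}.$$
This proves (a).

For (b), take an admissible $p\le B^{O(1)}$, and note that each coset of $G^\circ$ contains a nonempty positive word of length at most $|Q|$. Part (c) follows from (b) and Lemma 3.1. ∎

**Corollary 3.3.** A strictly increasing chain of closed subgroups of $G_e$, each having a dense set of rational points, has at most $6d^4$ members.

*Proof.* First suppose that each group is the closed group generated by finitely many rational matrices. Members of equal dimension have the same identity component, so the number of components at least doubles from one to the next. By Proposition 3.2(a), there are at most $3d^2$ members of each dimension. This gives at most $3d^2(d^2+1)\le6d^4$ members in all.

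It follows, by adding rational generators one at a time, that every closed subgroup with dense rational points is of this form. ∎

## 4. Shortening a product at an idempotent

Let $S\subseteq M_d(\mathbb C)$ be a closed monoid and $e\in S$ an idempotent of rank $r$. Following [B], put
$$H_e(S)=S\cap G_e,\qquad U(e)=\{x\in M_d(\mathbb C):\operatorname{rk}(exe)=r\}.$$
Then $H_e(S)$ is a closed subgroup of $G_e$. It is the unit group of $eSe$ and is open in $eSe$. If $e$ is rational and rational points are dense in $S$, they are dense in $eSe$, and hence in $H_e(S)$.

**Lemma 4.1.** Let $a,b\in S\cap U(e)$ have rank $r$, and let $x\in S$ satisfy $\operatorname{rk}(axb)=r$. Then $axb=ahb$ for some $h\in H_e(S)$. If $a,x,b,e$ are rational, $h$ can be taken rational.

*Proof.* Brion's formula here reads $a=a(eae)^{-1}a$. To check it, note that $\mathbb C^d=\ker a\oplus\operatorname{im}e$ and that the two sides agree on each summand. The same formula holds for $b$. Put
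$$h=(eae)^{-1}\,axb\,(ebe)^{-1}\in eSe.$$
Then $ahb=axb$. In particular $h$ has rank $r$, so $h\in H_e(S)$. ∎

For fixed $r$, write $\hat x=\Lambda^rx$ and $\tau(x)=\operatorname{tr}\hat x$. We allow $r=0$, with $\hat x=1$. Two facts follow from the observation that $\hat x$ has rank at most one whenever $\operatorname{rk}x\le r$.

* If $\operatorname{rk}x\le r$, then $\hat x^2=\tau(x)\hat x$. So $x$ is stable of rank $r$ if and only if $\tau(x)\ne0$.
* If $e$ is an idempotent of rank $r$, then $\hat e\hat x\hat e=\tau(ex)\hat e$ for all $x$. So $x\in U(e)$ if and only if $\tau(ex)\ne0$.

**Lemma 4.2.** Let $a$ be stable of rank $r$, and let $E$ be a set of idempotents of rank $r$. If $\widehat{e(a)}$ lies in the span of $\{\hat e:e\in E\}$, then $a\in U(e)$ for some $e\in E$.

*Proof.* The linear form $y\mapsto\operatorname{tr}(y\hat a)$ takes the value $\tau(a)\ne0$ at $\widehat{e(a)}$. So it is nonzero at some $\hat e$. ∎

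**Lemma 4.3.** Let $q=2^d$. If $a_1,\dots,a_q$ have rank at most $r$ and their product has rank $r$, then some factor $a_i\cdots a_j$ is stable of rank $r$.

*Proof.* Write $\hat a_i=u_i\lambda_i$, with $u_i$ a nonzero vector and $\lambda_i$ a linear form. The product is nonzero, so $\lambda_j(u_{j+1})\ne0$ for $j<q$. Also
$$\tau(a_i\cdots a_j)=\lambda_j(u_i)\prod_{i\le l<j}\lambda_l(u_{l+1}).$$
If no factor is stable, then $\lambda_j$ kills $u_1,\dots,u_j$ but not $u_{j+1}$. Then $u_1,\dots,u_q$ are independent, which contradicts $q>\binom dr$. ∎

Put $N=2^{(3d+2)(d+1)}$.

**Lemma 4.4.** Let $E$ be a set of at most $4^d$ rational idempotents of $S$. Suppose that each stable rational $a\in S$ lies in $U(e)$ for some $e\in E$ with $\operatorname{rk}e=\operatorname{rk}a$.

Then, in any product $a_1\cdots a_N$ of rational elements of $S$, some nonempty factor can be replaced by a rational element of $\bigcup_{e\in E}H_e(S)$ without changing the product.

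*Proof.* Let $M=2^{3d+2}$, so that $N=M^{d+1}$. Cut the product into $M$ blocks of equal length. If some block has larger rank than the whole product, pass to that block and repeat. The rank can increase at most $d$ times. So we find $M$ consecutive nonempty blocks which all have the same rank $r$ as their product.

Divide these blocks into $4^{d+1}$ runs of $2^d$ blocks. By Lemma 4.3, each run contains a stable factor of rank $r$. Three of these factors lie in the same $U(e)$, with $e\in E$ of rank $r$. Let $a$ and $b$ be the first and the third, and let $x$ be the nonempty factor between them. Then $axb$ has rank $r$, and Lemma 4.1 applies. ∎

## 5. Bounded nesting suffices

Fix a multilinear system. Let $T_0$ be the set of constants. Let $T_{k+1}$ consist of the trees $c(t)$, where $t\in T_k$ and $c$ is a possibly empty product of elementary contexts with side trees in $T_k$. These sets increase, and every tree lies in one of them. This is essentially the filtration by Strahler number.

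Let $X_k$ be the closure of the set of values of $T_k$. Let $S_k$ be the closed monoid generated by the elementary contexts with side trees in $T_k$. Rational points are dense in $S_k$. By continuity, $S_k$ contains every map $v\mapsto f(x_1,\dots,v,\dots,x_l)$, where $f$ is an operation and the $x_i$ lie in $X_k$. Moreover,
$$X_{k+1}=\overline{S_kX_k}.$$

**Theorem 5.1.** $\overline R=X_K$, where $K=(6d^4\,4^d+1)N=2^{O(d^2)}$.

*Proof.* **Step 1: an interval on which the groups are constant.** Choose increasing finite sets $E_k$ of rational idempotents of $S_k$ as follows. For each $r$, the matrices $\Lambda^re$, with $e\in E_k$ of rank $r$, should form a basis of
$$\operatorname{span}\{\Lambda^re: e\in S_k\text{ is a rational idempotent of rank }r\}.$$
Then $|E_k|\le\sum_r\binom dr^2\le4^d$. By Lemma 4.2, the pair $(S_k,E_k)$ satisfies the hypothesis of Lemma 4.4.

Call $k$ *active* if $E_{k+1}\ne E_k$, or if $H_e(S_{k+1})\ne H_e(S_k)$ for some $e\in E_k$. Each idempotent enters at most once, and by Corollary 3.3 its group then grows at most $6d^4-1$ times. So there are at most $6d^4\,4^d$ active indices. Hence there is $k$ with $k+N\le K$ such that
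$$E_{k+N}=E_k,\qquad H_e(S_{k+N})\subseteq S_k\quad\text{for all }e\in E_k.\tag{1}$$
Fix this $k$.

**Step 2: extended trees.** An *extended tree* may contain, besides the original operations, unary nodes labelled by rational elements of $S_k$. Its *depth* is the largest number of original nodes of positive arity on a path from the root to a leaf.

An extended tree of depth at most $j$ has a rational value in $X_{k+j+1}$. For $j=0$, the value lies in $S_kX_0\subseteq X_{k+1}$. For depth $j\ge1$, the value is $s\,f(x_1,\dots,x_l)$ with $s\in S_k$ and, by induction, all $x_i\in X_{k+j}$. It therefore lies in $S_{k+j}X_{k+j}\subseteq X_{k+j+1}$.

**Step 3: shortening.** Let $v\in R$. Choose an extended tree with value $v$ and with as few original nodes as possible. Suppose its depth is at least $N$. Take a subtree of depth exactly $N$ rooted at an original node, and a path that realises this depth.

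Cut the path just above each of its $N$ original nodes of positive arity, and just above its leaf. This gives $N$ consecutive contexts, each containing an original node. Their side trees have depth at most $N-1$, and so have values in $X_{k+N}$. Hence the matrices of these contexts are rational elements of $S_{k+N}$.

By Lemma 4.4 and (1), a nonempty run of these contexts can be replaced by a single node labelled by a rational element of $S_k$, without changing the value. This removes at least one original node, a contradiction.

So the depth is less than $N$, and $v\in X_{k+N}\subseteq X_K$. Conversely, $X_K\subseteq\overline R$ by definition. ∎

## 6. Quantitative closure of monoids

We next bound the cost of passing from $X_k$ to $X_{k+1}$. One cannot bound the length of a shortest product of prescribed rank, because matrix mortality is undecidable. We therefore use only generic ranks in irreducible families.

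A *pattern* is a tree or context that may contain additional unary nodes $c^+$, called *stars*. Here $c$ is an ordinary context whose matrix is neat. An *instance* is obtained by replacing each star, independently, by $c^j$ for some $j\ge1$. The *size* of a pattern is that of its instance with all exponents equal to $1$.

Let $Z(P)$ be the closure of the set of values of the instances of $P$. It is the closure of a multilinear image of a product of sets $C(c)$, so it is irreducible. For context patterns, $Z(PQ)=\overline{Z(P)Z(Q)}$. Applying Lemma 2.2 to one star at a time gives the following.

> **(†)** A polynomial of degree at most $D$ that is not identically zero on $Z(P)$ is nonzero at an instance of $P$ whose exponents are all at most $\nu(D)$.

For a finite set $\mathcal P$ of patterns, put $Z(\mathcal P)=\bigcup_{P\in\mathcal P}Z(P)$. For $L\ge n$ and $m\ge1$, call $\mathcal P$ *$(L,m)$-bounded* if it has at most $L$ members, each of size at most $L$ and with at most $m$ stars. Lemma 3.1 then gives
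$$\deg Z(\mathcal P)\le L^{m\operatorname{poly}(d)}.\tag{2}$$

For the rest of this section, $\mathcal A$ is an $(L,m)$-bounded set of context patterns, and $S$ is the closed monoid generated by $Z(\mathcal A)$.

**Lemma 6.1.** Let $s$ be a context of size at most $L$ whose matrix is a nonzero stable element of $S$, and let $e=e(s)$. Then $\overline{H_e(S)}=Z(\mathcal H_e)$ for an $(L^\kappa,d^2)$-bounded set $\mathcal H_e$.

*Proof.* Let $\tau$ be defined with $r=\operatorname{rk}e$. We construct contexts $g_1=s,g_2,\dots$ with matrices in $H_e(S)$. Suppose the first $i$ have size at most $L_i\ge L$ and generate the closed subgroup $G_i$. The groups will increase strictly, so $i\le6d^4$ by Corollary 3.3.

Suppose there is $h\in H_e(S)\setminus G_i$. By Proposition 3.2(c), some polynomial $p$ of degree at most $L_i^{\operatorname{poly}(d)}$ vanishes on $G_i$ but not at $h$. The polynomial
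$$z\longmapsto p(szs)\,\tau(szs)$$
is nonzero at $s^{-1}hs^{-1}\in S$. By Lemma 2.2 and then (†), it is nonzero at a context $z$ of size at most $L_i^{\operatorname{poly}(d)}$ that is a product of instances of members of $\mathcal A$.

Put $g_{i+1}=szs$. Its matrix lies in $H_e(S)\setminus G_i$, and we may take $L_{i+1}=L_i^{\operatorname{poly}(d)}$.

The process ends with $G_i=H_e(S)$ and
$$L_i\le L^{\operatorname{poly}(d)^{6d^4}}\le L^\kappa.$$
Proposition 3.2(b) now gives the required patterns $u\,w_1^+\cdots w_k^+$. ∎

**Proposition 6.2.** $S=Z(\mathcal B)$ for an $(L^\kappa,\kappa m)$-bounded set $\mathcal B$.

*Proof.* For $r=d,d-1,\dots,0$, we construct sets $\mathcal A_r,\mathcal B_r$ of context patterns such that all matrices in $Z(\mathcal A_r)$ have rank at most $r$, and
$$S=Z(\mathcal B_r)\cup\overline{\langle Z(\mathcal A_r)\rangle}.\tag{3}$$
Here $\langle\cdot\rangle$ denotes the set of nonempty products. Start with $\mathcal A_d=\mathcal A$, and let $\mathcal B_d$ consist of the empty context.

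Let $r\ge1$, and suppose that $\mathcal A_r$ and $\mathcal B_r$ are $(L',m')$-bounded, with $L'\ge L$ and $m'\ge m$.

**Good words.** A nonempty word $w=P_1\cdots P_l$ over $\mathcal A_r$ is itself a pattern. Call it *good* if $Z(w)$ contains a matrix of rank $r$.

For $a_i\in Z(P_i)$, the product $a_1\cdots a_l$ has rank $r$ exactly when all $\hat a_i$ and all $\hat a_i\hat a_{i+1}$ are nonzero. These are open conditions on the irreducible variety $\prod_iZ(P_i)$. So $w$ is good if and only if all its factors of length one or two are good.

**Colours.** Call a nonempty word $u$ of length at most $2^d$ *marked* if $\tau$ is not identically zero on $Z(u)$. By (†), a marked word has an instance $s_u$ of size at most $\kappa L'$ whose matrix is stable of rank $r$.

Among the idempotents $e(s_u)$, choose a set $E$ whose $r$th exterior powers form a basis of the span of all $\widehat{e(s_u)}$. Then $|E|\le4^d$. By Lemma 4.2, we can give each marked word $u$ a *colour* $e\in E$ such that $Z(u)$ meets $U(e)$. Lemma 6.1 provides an $(L'^\kappa,d^2)$-bounded set $\mathcal H_e$ for each $e\in E$.

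Suppose that $uxv$ is good, where $u$ and $v$ are marked with the same colour $e$ and $x$ may be empty. The hypotheses of Lemma 4.1 are nonempty open conditions on the irreducible variety $Z(u)\times Z(x)\times Z(v)$. Therefore
$$Z(uxv)\subseteq\overline{Z(u)\,H_e(S)\,Z(v)}.\tag{4}$$

**Covering the good words.** Cut a good word $w$ into blocks of length $2^d$ and a shorter remainder. By Lemma 4.3, each block contains a marked factor. Choose one and give its colour to the block.

Take the first block and the last block having the same colour. If these are different blocks, apply (4) between their chosen factors. Continue with the blocks that follow. Each round uses a new colour and retains at most two blocks and one group.

Put $\ell=4^d(2^{d+1}+1)+2^d$. Let $\mathcal C$ be the set of products of at most $\ell$ members of $\mathcal A_r\cup\bigcup_e\mathcal H_e$, including the empty product. We have shown that
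$$Z(w)\subseteq Z(\mathcal C)\subseteq S$$
whenever $w$ is good or empty.

**Lowering the rank.** Let $\mathcal N$ be the set of words of length one or two that are not good. Every nonempty word that is not good can be written as
$$w_0y_1w_1\cdots y_tw_t,$$
where $t\ge1$, $y_i\in\mathcal N$, and each $w_i$ is good or empty. To see this, repeatedly cut after the earliest-ending factor that lies in $\mathcal N$.

Thus (3) holds for
$$\mathcal A_{r-1}=\mathcal C\mathcal N\mathcal C,\qquad \mathcal B_{r-1}=\mathcal B_r\cup\mathcal C.$$
All matrices in $Z(\mathcal A_{r-1})$ have rank less than $r$. Since $\ell=2^{O(d)}$, both new sets are $(L'^\kappa,\kappa m')$-bounded.

After $d$ steps the sets are $(L^\kappa,\kappa m)$-bounded, and $Z(\mathcal A_0)\subseteq\{0\}$. Take $\mathcal B=\mathcal B_0\cup\mathcal A_0$. ∎

## 7. Upper bounds and applications

The algorithms do not construct patterns. They use only the resulting numerical bounds, through the next lemma.

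**Lemma 7.1.** Consider a system on $\mathbb Q^q$ of bit length $n$, with arities at most $a\ge1$. One can compute a basis of the polynomials of degree at most $D$ that vanish on all values of trees of size at most $s$, in time $(ns(D+1)^q)^{O(a)}$.

*Proof.* For $j=1,\dots,s$, we compute a set $R_j$ of at most $(D+1)^q$ values of trees of size $j$. It will impose the same linear conditions on polynomials of degree at most $D$ as all trees of size $j$.

Form all $f(x_1,\dots,x_l)$ with $x_i\in R_{j_i}$ and $1+\sum_i j_i=j$. These candidates suffice, because $p\circ f$ has degree at most $D$ in each argument whenever $\deg p\le D$. Select $R_j$ from them by Gaussian elimination on their vectors of monomials. Finally, solve the linear conditions given by $\bigcup_jR_j$.

All points used have entries of $O(ns)$ bits, which gives the time bound. ∎

**Proof of Theorem A(2) and A(3).** Regard the generators as unary operations on $\mathbb Q^d$, and add the constant $0$. Contexts are then words. Proposition 6.2 and (2) give $\deg X\le n^\kappa$. By Lemma 2.1, the ideal of $X$ is generated in degree at most $D=n^\kappa$.

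If the generators are invertible, then $X$ is the closure of the group that they generate. By Proposition 3.2(c), $X$ has degree at most $D=n^{\operatorname{poly}(d)}$, and is cut out by polynomials of degree at most $D$.

In either case, Lemma 2.2 shows that a polynomial of degree at most $D$ vanishes on $X$ once it vanishes on all words of length less than $\nu(D)$. Apply Lemma 7.1, with $a=1$, to the system on $M_d(\mathbb Q)$ whose constant is the identity and whose operations are the left multiplications by the generators. ∎

**Proof of Theorem B.** We construct $(L_k,m_k)$-bounded sets $\mathcal P_k$ of tree patterns with $Z(\mathcal P_k)=X_k$. Start with the constants, $L_0=n$ and $m_0=1$.

The elementary contexts with side patterns in $\mathcal P_k$ form an $(L_k^{n+2},nm_k)$-bounded set, and they generate the closed monoid $S_k$. Apply Proposition 6.2, and substitute the members of $\mathcal P_k$ into the resulting context patterns. This gives $\mathcal P_{k+1}$, with
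$$L_{k+1}=L_k^{n\kappa},\qquad m_{k+1}=n\kappa\,m_k,$$
where $\kappa$ is independent of $k$.

Take $K=2^{O(d^2)}$ from Theorem 5.1. The quantity $(n\kappa)^K$ is again of the form $n^\kappa$, so $L_K\le2^{n^\kappa}$ and $m_K\le n^\kappa$. Since $\overline R=Z(\mathcal P_K)$, inequality (2) gives $\deg\overline R\le2^{n^\kappa}$.

By Lemma 2.1, the ideal of $\overline R$ is generated in degree at most $D=2^{n^\kappa}$. By (†), a polynomial of degree at most $D$ vanishes on $\overline R$ once it vanishes on all trees of size at most $L_K\nu(D)$. Lemma 7.1, with $a\le n$, completes the proof. ∎

**Proof of Theorem A(1).** In polynomial time, bring the grammar into a form with rules $A\to BC$, $A\to B$, $A\to a$ and $A\to\varepsilon$. Let $\mathbb A$ be the algebra $\mathbb Q\times M_d(\mathbb Q)$, and put $\psi(w)=(1,\varphi(w))$. Let $V$ be the direct sum of one copy of $\mathbb A$ for each nonterminal, with inclusions $\iota_A$.

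To the four kinds of rules attach, respectively, the operations
$$(x,y)\mapsto\iota_A(x_By_C),\qquad x\mapsto\iota_A(x_B),\qquad \iota_A\psi(a),\qquad\iota_A\psi(\varepsilon).$$
Add the constant $0$. This is a multilinear system of bit length $n^{O(1)}$.

A tree that is not a derivation tree has value $0$. So, if $\mathcal L_A$ is the language generated by $A$,
$$R=\{0\}\cup\bigcup_A\iota_A\psi(\mathcal L_A).$$
Let $A$ be the start symbol. Then $X$ is identified with the intersection of $\overline R$ and the affine subspace $\iota_A(\{1\}\times M_d(\mathbb C))$.

Restriction to this subspace maps the ideal of $\overline R$ onto the ideal of $X$. Indeed, write $(t,z)$ for the coordinates of the $A$-summand. If $p$ vanishes on $X$, then $t\,p(z)$ vanishes on $R$. Now apply Theorem B. ∎

**Corollary 7.2.** Consider an affine program with global variables, nondeterministic branching, recursive procedure calls and a rational initial state, as in [ANSW]. The ideal of all polynomial invariants at each program point is computable in triply exponential time.

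*Proof.* The sequences of assignments along executions that reach a given point form a context-free language, with a grammar of polynomial size. Write the assignments as matrices acting on vectors $(1,x)$. Reverse the words, and append a letter whose matrix has the initial vector $(1,x_0)$ as its first column and zeros elsewhere. The resulting matrices encode exactly the reachable states. Apply Theorem A(1). ∎

**Corollary 7.3.** The ideal of $\overline{\varphi(\mathcal L)}$ is computable in elementary time when $\mathcal L$ is given by a multiple context-free grammar.

*Proof.* A nonterminal now generates $k$-tuples of words, for some $k$ depending on the nonterminal. A rule concatenates terminals and components of its arguments, using each component at most once. Give the nonterminal the summand $\mathbb A^{\otimes k}$, and represent $(w_1,\dots,w_k)$ by $\psi(w_1)\otimes\dots\otimes\psi(w_k)$.

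Every rule induces a multilinear operation. An unused component is removed by the first projection $\mathbb A\to\mathbb Q$. The system has exponential size, and the proof of Theorem A(1) applies. ∎

A *weighted tree automaton* over $\mathbb Q$ is a multilinear system together with a linear form $\lambda$. It assigns to each tree the number obtained by applying $\lambda$ to its value. It is *deterministic* if each operation sends every tuple of basis vectors to a multiple of a basis vector. For word automata, the second assertion below is due to Bell and Smertnig [BS].

**Corollary 7.4.** It is decidable whether a weighted tree automaton over $\mathbb Q$ takes only finitely many values, and whether it is equivalent to a deterministic one.

*Proof.* For the first question, test whether $\lambda(\overline R)$ is finite.

For the second, minimise the automaton by linear algebra. That is, restrict to the span of $R$ and factor out the vectors $v$ with $\lambda(cv)=0$ for all contexts $c$. The value of a tree $t$ is then identified with the function $c\mapsto\lambda(c(t))$, which depends only on the function computed by the automaton.

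If an equivalent deterministic automaton exists, these functions lie on finitely many lines through the origin. Conversely, suppose that the minimised reachable set lies on finitely many such lines. Choose a nonzero reachable vector on each line that contains one. Taking these vectors as states gives an equivalent deterministic automaton.

To test the condition, add the operation $v\mapsto2v$. The closure of the new reachable set is $\overline{\mathbb C\cdot R}$, and the condition holds exactly when this cone has dimension at most one. ∎

## 8. Lower bounds

We prove Theorem A(4). If a line meets $X$ in exactly $t$ points, where $0<t<\infty$, then every system of equations for $X$ contains a polynomial that is nonzero on the line and has at least $t$ roots on it.

**Groups.** For $1\le i<d$, let $g_i$ be the diagonal matrix with $4$ in position $i$, $1/2$ in position $i+1$, and $1$ elsewhere. The characters of the diagonal torus that are trivial on all $g_i$ are the multiples of $(1,2,\dots,2^{d-1})$. So $X$ consists of the diagonal matrices satisfying
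$$x_1x_2^2\cdots x_d^{2^{d-1}}=1.$$
It meets the line of scalar matrices in $2^d-1$ points, and the input has length $O(d^3)$.

For the other two cases, let $p_1,\dots,p_k$ be the first $k$ primes and let $P=p_1\cdots p_k\ge2^k$. We define a language $\mathcal L$ and deterministic finite automata $\mathcal D_1,\dots,\mathcal D_k$, where $\mathcal D_i$ has $p_i$ counting states and a rejecting sink. Some letters carry a bit, whose value the automata ignore.

**Monoids.** The letters are the pairs $(b,i)\in\{0,1\}\times\{1,\dots,k\}$, and $\mathcal L=\Sigma^*$. The automaton $\mathcal D_i$ counts letters modulo $p_i$. It enters the sink if it reads $(b,i)$ at count $-1$, and it accepts at count $-1$.

A word accepted by all the automata cannot continue after $P-1$ letters, so it has exactly $\ell=P-1$ letters. Such a word exists, since each $j$ with $0\le j<P-1$ is different from $-1$ modulo some $p_i$.

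**Context-free languages.** Let $\mathcal L$ be generated by
$$A\to0\mid1\mid[_i\,A\,A\,]\qquad(1\le i\le k).$$
The automaton $\mathcal D_i$ tracks the bracket depth modulo $p_i$. It enters the sink if it reads $[_i$ at depth $-1$, or a bit at a depth other than $-1$. All its other states accept.

A word of $\mathcal L$ accepted by all the automata opens no bracket at depth $P-1$, so all its bits lie at exactly that depth. It therefore describes a complete binary tree and has $\ell=2^{P-1}$ bits. Such a word exists, by choosing the bracket indices as before.

**The matrices.** In both cases, let the matrix of a letter be the direct sum of its transition matrices in $\mathcal D_1,\dots,\mathcal D_k$ and one $2\times2$ block. This block is $\begin{pmatrix}2&b\\0&1\end{pmatrix}$ if the letter carries the bit $b$, and the identity otherwise. The input has length $k^{O(1)}$.

Fix $w\in\mathcal L$ accepted by all the automata. Consider the line on which the transition blocks equal those of $w$ and the last block is
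$$\begin{pmatrix}2^\ell&y\\0&1\end{pmatrix},\qquad y\in\mathbb C.$$
Every word of $\mathcal L$ with the same transition blocks as $w$ is accepted by all the automata, so it has $\ell$ bits. All choices of these bits occur. The transition blocks take only finitely many values, so taking the closure adds no further points with these blocks. Hence the line meets $X$ exactly at $y=0,1,\dots,2^\ell-1$.

Every system of equations for $X$ therefore contains a polynomial of degree at least $2^\ell$ whose restriction to the line is nonzero and has at least $2^\ell-1$ positive roots. By Descartes' rule of signs, this restriction has at least $2^\ell$ monomials. The line is parallel to a coordinate axis, so the polynomial itself has at least as many.

Finally, $\ell\ge2^k-1$ for monoids and $\ell\ge2^{2^k-1}$ for context-free languages. This proves Theorem A(4). ∎
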